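\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\PB}{\mathsf{PB}}
\newcommand{\CB}{\mathsf{CB}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\title{Tall pucks, Gutkin angles, and positive metric entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

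\begin{document}

\begin{abstract}
We prove that the puck (or coin) billiard over any noncircular analytic table of positive curvature has positive metric entropy for every sufficiently large height $h$, and that the entropy is asymptotic to $\log h$. We also show that invariant circles of constant angle are asymptotically the only obstruction to ergodicity. There are finitely many of them (none for an ellipse), and each annulus between them is filled by a single Bernoulli component, up to a set whose measure tends to zero. The same holds for pensive billiards with a steep monotone analytic delay. Both results follow from a general theorem on analytic area-preserving maps composed with a strong shear.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{pensive billiard}, as defined by Drivas, Glukhovskiy and Khesin \cite{DGK}, is the classical billiard map followed by a slide along the boundary whose length depends on the angle of incidence $\theta$. The basic example is Bialy's \emph{puck billiard} \cite{Bialy}. It describes geodesics on the surface of the solid cylinder $D\times[0,h]$, and its slide has length $h\cot\theta$. If the table $D$ is a disk, then $\theta$ is conserved. Bialy asked whether other pucks can be integrable, and whether a puck can be ergodic. Integrability and ergodic properties of general pensive billiards are among the problems raised in \cite{DGK}.

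In this paper we describe the behavior of most orbits on a tall puck, for \emph{every} analytic table of positive curvature other than the disk and for \emph{every} large height. The metric entropy is $(1+o(1))\log h$. Unless $D$ has an invariant circle of constant angle, a property studied by Gutkin \cite{Gutkin}, one Bernoulli component occupies all but $o(1)$ of the phase space. This settles Bialy's question on ergodicity asymptotically as $h\to\infty$. We do not prove that the exceptional set is null at any finite height.

Barbieri and Clarke \cite{BC} found KAM curves for thin and for nearly circular pucks, and proved that tall noncircular pucks have horseshoes; see also \cite{BBB} for thin pucks. Horseshoes have zero area, and so say nothing about typical orbits. For classical convex billiards, positive metric entropy is well known for special nonsmooth tables \cite{Bun,Woj}. Smooth examples are obtained by perturbation, see \cite{Density} and the underlying work \cite{BT}.

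Our proof builds on the recent theorem of OpenAI \cite{OAI} that Chirikov's standard map has positive metric entropy for all large parameters $k$, and on its sharpening to $\log k+O(1)$ by Slijep\v{c}evi\'c \cite{Sli}. From \cite{OAI} we take the view of derivative growth as a semimetric on time, and the two kinds of estimates on which everything rests: cancellations of growth are rare, and a stretch of fast growth (a bridge) makes its two ends nearly independent. The comparison of past and future at matched scales, and the use of bridges to remove intermediate growth rates, also come from there. Closing the argument by a quadratic inequality is as in \cite{Sli}.

Those papers exclude cancellations by computing with the sine function. For an arbitrary table there are no formulas, and our main new ingredient is a rigidity argument that replaces them (Lemma \ref{lem:porous}). We also have to deal with a noncompact phase space on which the angle mixes slowly. We give a short new induction over scales, and we obtain an ergodic component of almost full measure.

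The paper is organized as follows. In Section \ref{sect:main} we state the results and reduce them to a theorem on strongly sheared maps. Section \ref{sect:cost} introduces the cost of a time interval, which measures the loss of derivative growth. Cancellations are treated in Section \ref{sect:cancel} and bridges in Section \ref{sect:bridge}. In Section \ref{sect:proof} we combine them and finish the proof.

\section{Pensive billiards with a steep delay}\label{sect:main}

\subsection{The main theorem}
Let $D\subset\R^2$ be a convex domain of perimeter $2\pi$ whose boundary is real-analytic and has positive curvature. Let $s\in\T=\R/2\pi\mathbb Z$ be the arc length. The classical billiard map $\CB=(S_{\sf cl},\Theta_{\sf cl})$ acts on $\T\times(0,\pi)$ and preserves the probability measure $\mu=\frac1{4\pi}\sin\theta\,ds\,d\theta$.

\begin{defi}
A function $\ell(\theta)$ is an \emph{admissible profile} if either $\ell=\cot$, or $\ell$ is real-analytic on $[0,\pi]$ and $\ell'$ has no zeros there. The pensive billiard with delay $h\ell$ is the map
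\[
\PB_h=\big(S_{\sf cl}+h\,\ell(\Theta_{\sf cl}),\ \Theta_{\sf cl}\big).
\]
An angle $\theta_0\in(0,\pi)$ is a \emph{Gutkin angle} of $D$ if the circle $\{\theta=\theta_0\}$ is $\CB$-invariant.
\end{defi}

For $\ell=\cot$ this is the puck of height $h$. Every $\PB_h$ preserves $\mu$ and the circles of all Gutkin angles.

\begin{theorem}\label{thm:main}
Suppose that $D$ is not a disk, and let $\ell$ be an admissible profile. Then $D$ has finitely many Gutkin angles. Let $\mathbb A_0,\dots,\mathbb A_r$, $r\ge0$, be the annuli into which their circles cut the phase space. For every $\ve>0$ there is $h_0$ such that for all $h\geq h_0$:
\begin{itemize}
\item the metric entropy of $\PB_h$ with respect to $\mu$ lies between $(1-\ve)\log h$ and $(1+\ve)\log h$;
\item each $\mathbb A_j$ contains an invariant set of measure at least $(1-\ve)\mu(\mathbb A_j)$ on which $\PB_h$ is Bernoulli and has Lyapunov exponent at least $(1-\ve)\log h$.
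\end{itemize}
\end{theorem}

\begin{cor}
Among analytic tables of positive curvature, only the disk has arbitrarily tall pucks of zero metric entropy. The measure of the largest ergodic component of the puck tends to $1$ as $h\to\infty$ if and only if $D$ has no Gutkin angle.
\end{cor}

\begin{example}
The angle $\pi/2$ is a Gutkin angle exactly for tables of constant width. Any other Gutkin angle of a noncircular table solves $\tan n\theta=n\tan\theta$ for some integer $n>1$, see \cite{Gutkin}. A noncircular ellipse has no Gutkin angle. Indeed, its billiard conserves $\rho(s)^{1/3}\sin\theta$, where $\rho$ is the radius of curvature. A chord leaving one end of the major axis at a Gutkin angle must therefore arrive at the other end. The angle would be $\pi/2$, but the ellipse does not have constant width.
\end{example}

\subsection{Strongly sheared maps}
Let $I\subset\R$ be an open interval, possibly unbounded, and let $X=\T\times I$ have coordinates $(s,y)$. Let $\mu=\nu(y)\,ds\,dy$ be a probability measure on $X$, where $\nu$ is continuous and $0<\nu(y)\le C/(1+y^2)$. Consider an orientation-preserving diffeomorphism $B=(S,G)$ of $X$ which preserves $\mu$ and has the following properties.
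\begin{itemize}
\item[(H1)] For some $r_0>0$, both $B$ and $B^{-1}$ extend holomorphically, with bounded first derivatives, to the complex $r_0$-neighborhood of $X$.
\item[(H2)] For every $y\in I$ the function $G(\cdot,y)$ is not constant.
\item[(H3)] For some $y\in I$ the functions $1$, $G_s(\cdot,y)$, $G_y(\cdot,y)$ are linearly independent.
\end{itemize}
Put $\Sh(s,y)=(s+hy,y)$ and $f=\Sh\circ B$, and let $\lambda_+=\lim\frac1n\log\|Df^n\|$.

\begin{theorem}\label{thm:shear}
As $h\to\infty$, one has $\int\lambda_+\,d\mu=(1+o(1))\log h$, and $f$ has an invariant set of measure $1-o(1)$ on which all powers $f^q$, $q\ge1$, are ergodic.
\end{theorem}

\begin{remark}
The kick $G=y+\sin s$ of the standard map violates (H3). Thus Theorem \ref{thm:shear} and the results of \cite{OAI,Sli} concern disjoint classes of maps.
\end{remark}

\subsection{Reduction to Theorem \ref{thm:shear}}

\begin{prop}\label{prop:billiard}
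In the setting of Theorem \ref{thm:main} there are finitely many Gutkin angles. In the coordinate $y=\ell(\theta)$, the restriction $B$ of $\CB$ to each $\mathbb A_j$, with the normalized measure, satisfies all the assumptions above.
\end{prop}

\begin{proof}
The angle between a chord and the boundary is an analytic function of the two endpoints, also across the diagonal, where its derivative in the second endpoint is half the curvature. Hence $\CB^{\pm1}$ extend analytically to a neighborhood of $\T\times[0,\pi]$. By \cite{Laz},
\begin{equation}\label{eq:laz}
\Theta_{\sf cl}=\theta-\tfrac23\rho'(s)\theta^2+O(\theta^3).
\end{equation}
A similar expansion holds at $\theta=\pi$, since $\theta\mapsto\pi-\theta$ conjugates $\CB$ to its inverse. If $\Theta_{\sf cl}(\cdot,\theta)$ is constant, it equals $\theta$ by area preservation. So the Gutkin angles are the zeros in $(0,\pi)$ of the analytic function $\int(\partial_s\Theta_{\sf cl})^2ds$. As $\rho$ is not constant, \eqref{eq:laz} shows that there are finitely many. This also gives (H2).

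For a bounded profile, (H1) and the bound on $\nu$ are now clear. For the puck, $\nu$ is proportional to $(1+y^2)^{-3/2}$, and by \eqref{eq:laz} the function
\[
G-y=\frac{\sin(\theta-\Theta_{\sf cl})}{\sin\theta\,\sin\Theta_{\sf cl}}
\]
is analytic on $\T\times[0,\pi]$. The function $\operatorname{arccot}$ has bounded derivative on a thin complex strip around $\R$, and maps it into a small neighborhood of $[0,\pi]$. This gives (H1).

Suppose that (H3) fails. By (H2) we then have $G_y=p(y)+q(y)G_s$ on $X$, with $p,q$ analytic. Hence $G=A(y)+g(s+\beta(y))$, where $A'=p$ and $\beta'=q$. So the oscillation of $G(\cdot,y)$ is a constant $w>0$. But this oscillation tends to zero at a Gutkin angle, and for a bounded profile also at $\theta=0,\pi$. The only remaining case is the puck with $I=\R$.

At a critical point of $g$ we have $G_s=0$, so $A'=G_y\neq0$. Since $A(y)-y$ is bounded, $A$ is an increasing bijection of $\R$. The strip $\{(y,G(s,y))\}\subset\R^2$ has vertical sections of length $w$. By reversibility it is symmetric under $(y,y')\mapsto(-y',-y)$, so its horizontal sections have length $w$ too. This means that $A(y+w)=A(y)+w$. The periodic function $A(y)-y$ has a limit at infinity, because the mean of $G-y$ over $s$ does. Hence it is constant.

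Consequently the random variable $G-y$ is independent of $y$ with respect to $\mu$. But $G$ and $y$ have the same distribution. Comparing characteristic functions near zero gives $G-y=0$, contrary to (H2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:shear} on each $\mathbb A_j$. Since $\lambda_+\le\log h+C$, the constant value of $\lambda_+$ on the large component is $(1+o(1))\log h$. By recurrence, the exponents in the coordinates $(s,y)$ and $(s,\theta)$ agree almost everywhere.

In the coordinates $(s,\theta)$ the measure $\mu$ has bounded density, and the first two derivatives of $\PB_h^{\pm1}$ are bounded by a negative power of the distance to the boundary. So Pesin theory for maps with singularities applies \cite{KS}. It gives two facts. The entropy equals $\int\lambda_+d\mu$. Also, an invariant set of positive measure with nonzero exponents, on which all powers of the map are ergodic, is Bernoulli (see also \cite{CH,OW}).
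\end{proof}

\section{The cost of a time interval}\label{sect:cost}

\subsection{Notation}
The rest of the paper proves Theorem \ref{thm:shear}. We write $z_j=(s_j,y_j)=f^jz$, and $\PP,\E$ refer to $\mu$. The parameter $h$ is large, and $o(1)$ refers to $h\to\infty$. Constants $C$ do not depend on $h$, on lengths of time intervals, or on the integers $n_0,n_1$ introduced below. Norms are Euclidean in $(s,y)$. We fix $\alpha=1/100$.

To treat the past in the same way as the future, put $R(s,y)=(-s,y)$ and $\wt B=(\wt S,\wt G)=RB^{-1}R$. Then $R\,\Sh^{-1}R=\Sh$, and $\wt B$ preserves $\mu$ and satisfies (H1) and (H2). After decreasing $r_0$, the maps $B,\wt B$ have bounded second derivatives, and Jacobians bounded away from zero, on the complex neighborhood. Choose $M=C_0h$ so that it bounds the first two derivatives of $\Sh\circ B$, $\Sh\circ\wt B$, $\Sh\circ R$ there, and the first derivatives of $f^{-1}$, $B\circ\Sh$, $\wt B\circ\Sh$ on $X$.

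Following \cite{OAI}, for $P=Df^{j-i}(z_i)$ define
\[
d(i,j)=\log_M\frac{\|P\|}{\sqrt{\det P}},\qquad (i|k)_j=\tfrac12\big(d(i,j)+d(j,k)-d(i,k)\big).
\]
Up to the factor $2\log M$, the number $d(i,j)$ is the distance between two points of a path in the hyperbolic plane $SL_2(\R)/SO(2)$. Hence $d$ is a semimetric with $d(i,j)\le|i-j|$, and it satisfies Gromov's inequality \cite{GH}
\begin{equation}\label{eq:gromov}
(i|k)_j\ge\min\{(i|l)_j,(l|k)_j\}-\kappa,\qquad \kappa=C/\log M .
\end{equation}
The \emph{deficit} of an interval is $\Delta[i,j]=j-i-d(i,j)\geq 0$.

We use Pliss' lemma \cite{Pliss} in the following form. If nonnegative numbers $u_1,\dots,u_n$ have sum $\sigma$, then for all but at most $\sigma/\alpha$ indices $i$ one has $u_{k+1}+\dots+u_i\le\alpha(i-k)$ for every $0\le k<i$.

\subsection{Short times}

\begin{lemma}\label{lem:short}
For fixed $n$ one has $\E\Delta[0,n]=o(1)$. For every bounded continuous function $\chi$,
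\[
\lim_{n\to\infty}\lim_{h\to\infty}\E\Big|\frac1n\sum_{j=0}^{n-1}\chi(z_j)-\int\chi\,d\mu\Big|=0 .
\]
\end{lemma}

\begin{proof}
By induction, $\partial_sz_n=O(h^n)$, $\partial_s^2z_n=O(h^{2n-1})$, and
$\partial_ss_n=h^n\big(\prod_{j<n}G_s(z_j)+O(1/h)\big)$.
Each $z_j$ has law $\mu$, and $G_s\ne0$ almost everywhere by (H2). This proves the first claim.

Let $\varphi$ be smooth with compact support in $\{G_s\neq0\}^n$, and let $k\ne0$ be an integer. Integration by parts in $s$ gives $\E[\varphi(z_0,\dots,z_{n-1})\exp(\sqrt{-1}\,ks_n)]=O(1/h)$. So the process $(z_j)$ converges in law to the stationary Markov chain in which $y_{j+1}=G(z_j)$, while $s_{j+1}$ is uniform and independent of the past.

It remains to check that this chain is ergodic. The indicator of an invariant set has the form $u(y)$, with $u(y)=u(G(s,y))$ almost everywhere. Every circle contains a point where $G_s\ne0$, and near that point $(y,G)$ are coordinates. Hence $u$ is essentially constant near each point of $I$, and therefore on $I$.
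\end{proof}

Fix a Lipschitz function $\chi:X\to[0,1]$ with compact support $K\subset\{G_s\ne0\}$ and $\int\chi\,d\mu>0.99$. Fix a compact interval $I_0\subset I$ such that $\T\times I_0$ contains $K\cup B(K)$ in its interior. Given an integer $n_0\ge1$, let
\[
b(z)=\min\Big\{1,\ 20\Big(0.95-\frac1{n_0}\sum_{j=0}^{n_0-1}\chi(z_j)\Big)_+\Big\}.
\]
By Lemma \ref{lem:short}, $\E b$ is arbitrarily small if first $n_0$ and then $h$ are large. Note that $K$ stays fixed.

\begin{defi}
The \emph{cost} and the \emph{mean cost} of a time interval are
\[
c[i,j]=\Delta[i,j]+\sum_{i\le k<j}b(z_k),\qquad x[i,j]=\frac{c[i,j]}{j-i}\in[0,2].
\]
We put $\bar x_n=\E\,x[0,n]$.
\end{defi}

For $i\le j\le k$ we have
\begin{equation}\label{eq:add}
c[i,k]=c[i,j]+c[j,k]+2(i|k)_j .
\end{equation}
Thus the cost is superadditive and monotone under inclusion, and $\bar x_{2n}\ge\bar x_n$. Adding one step to an interval raises its cost by at most $3$. Since the average in the definition of $b$ exceeds $0.9$ whenever $b<1$,
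\begin{equation}\label{eq:freq}
\#\{k\in[i,j):z_k\in K\}\ge0.9\,(j-i-c[i,j])-n_0 .
\end{equation}
Finally, the product rule shows that for $m\ge n_0$
\begin{equation}\label{eq:lip}
x[-2m,0]\ \text{ and }\ x[0,2m]\ \text{ are $M^{5m}$-Lipschitz functions of }z .
\end{equation}

\subsection{Two consequences of Gromov's inequality}
The first is the usual local-to-global principle for quasi-geodesics \cite{GH}.

\begin{lemma}\label{lem:local}
Let $2\kappa\le a\le1/20$ and $r\geq2$. If $x[im,(i+2)m]\le a$ for $0\le i\le r-2$, then $x[0,rm]\le5a$.
\end{lemma}

\begin{proof}
Write $t_i=im$. Then $(t_{i-1}|t_{i+1})_{t_i}\le am$ and $d(t_{i-1},t_i)\ge(1-2a)m>2(am+\kappa)$. We claim that $(0|t_{i+1})_{t_i}\le am+\kappa$. This holds for $i=1$. If it holds for $i-1$, then
\[
(0|t_{i-1})_{t_i}=d(t_{i-1},t_i)-(0|t_i)_{t_{i-1}}>am+\kappa,
\]
and \eqref{eq:gromov} gives it for $i$. By \eqref{eq:add}, $c[0,rm]\le2amr+2r(am+\kappa)\le5amr$.
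\end{proof}

\begin{lemma}\label{lem:shadow}
Uniformly in $N$,
\[
\bar x_N\le\E b+2\,\PP\big(\Delta[-k,0]>k/10\text{ for some }1\le k\le N\big)+o(1).
\]
\end{lemma}

\begin{proof}
We have $\Delta[0,N]=\sum_{j<N}\big(\Delta[j,j+1]+2(0|j+1)_j\big)$, and always $(0|j+1)_j\le1$. Suppose that $j\ge1$ and that $\Delta[j-k,j]\le k/10$ for $1\le k\le j$. Then $(j-k-1|j-k)_j\ge0.9k-0.05$ for $1\le k<j$. Descending induction from $k=j$, using \eqref{eq:gromov}, gives $(0|j-k)_j\ge0.8k$. In particular $(0|j-1)_j\ge0.8$. Applying \eqref{eq:gromov} once more,
\[
0.8\,(0|j+1)_j\le(j-1|j+1)_j+\kappa\le\Delta[j-1,j+1]+\kappa .
\]
Now take expectations and use Lemma \ref{lem:short}.
\end{proof}

\section{Cancellations of growth}\label{sect:cancel}

In this section we show that two adjacent cheap intervals rarely have an expensive union.

\begin{prop}\label{prop:cancel}
There are $\delta_0,c_0>0$ such that for all large $h$ and all $n\ge Cn_0$ the event
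\[
\mathcal C_n=\big\{c[-n,0]\le\delta_0n,\quad c[0,n]\le\delta_0n,\quad c[-n,n]>n/40\big\}
\]
has probability at most $C\exp(-c_0n)$.
\end{prop}

On $\mathcal C_n$ the directions contracted by the future and by the past almost coincide. At the scale $M^{-i}$, each of these two direction fields has ripples of size $M^{-2i}$, with profiles
\[
F=G_y/G_s\qquad\text{and}\qquad\wt F=\wt G_y/\wt G_s .
\]
We will see that the ripples cannot agree at three consecutive scales. Note that $F(\cdot,y)$ and $\wt F(\cdot,y)$ have real poles for every $y\in I$, since $G_y\neq0$ wherever $G_s=0$, and likewise for $\wt G$.

\subsection{Magnifying a segment}
Put $\Phi_k=f^k$. Put also $\wt\Phi_0=\mathrm{id}$ and $\wt\Phi_k=RBf^{-k}$ for $k\geq1$, so that $\wt\Phi_1=\Sh\circ R$ and $\wt\Phi_{k+1}=\Sh\circ\wt B\circ\wt\Phi_k$. Objects attached to the second sequence carry a tilde. Invariance of $\mu$ gives, for $k\ge1$,
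\begin{equation}\label{eq:det}
\det D\Phi_k=\nu(y_0)/\nu(y_k),\qquad\det D\wt\Phi_k=-\nu(y_0)/\nu(\wt y_k).
\end{equation}
The absolute values of these numbers lie between $C^{-k}$ and $C^k$. The difference in sign will be essential.

Let $\e,\e'$ be the vectors $\partial_s,\partial_y$ in either order. The \emph{slope} of a covector $\xi$ is $\slope\xi=\xi(\e')/\xi(\e)$. For any matrix $P$,
\begin{equation}\label{eq:slope}
\slope(\xi'P)-\slope(\xi P)=\pm\frac{(\xi\wedge\xi')\det P}{\xi(P\e)\,\xi'(P\e)},
\end{equation}
where the sign depends only on the order of $\e,\e'$. Given $z\in X$, let $z_k(\tau)=\Phi_k(z+\tau\e)$ and $v_k(\tau)=z_k'(\tau)$.

\begin{lemma}\label{lem:magnify}
Let $i\ge1$, $t=ds(v_i(0))$ and $J=\det D\Phi_i(z)$. Assume that
\begin{equation}\label{eq:hyp}
|v_k(0)|\le2M^{-(1-\alpha)(i-k)}|t|\qquad\text{for }0\le k\le i .
\end{equation}
Then the following hold for real $u=t\tau$ with $|u|\le M^{3/4}$, uniformly in $i$ and $z$.
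\begin{itemize}
\item[(a)] $|v_k(\tau)|\le4M^{-(1-\alpha)(i-k)}|t|$ for $k\le i$, and $\det D\Phi_i(z+\tau\e)=(1+o(1))J$.
\item[(b)] $z_i(\tau)=z_i(0)+\big(u+O(M^{-1+2\alpha}u^2),\,o(1)\big)$ and $v_i(\tau)=t\,\big(1+o(1),\,O(M^{-1+\alpha})\big)$.
\item[(c)] For some polynomial $\Pi$ of degree at most two,
\[
\slope\big(ds\circ D\Phi_i(z+\tau\e)\big)=\frac J{t^2}\Big(\Pi(u)+O(M^{-1+12\alpha}|u|^3)\Big).
\]
\end{itemize}
The same is true for the sequence $\wt\Phi_k$.
\end{lemma}

\begin{proof}
For $1\le l\le i$ let $\mathbb D_l$ be the complex disk $|u|\le M^{(1-4\alpha)l}$. We claim that on $\mathbb D_l$, for $k\le i-l+1$,
\begin{equation}\label{eq:dv}
|v_k(\tau)-v_k(0)|\le32\,|u|\,|t|\,M^{1-2(1-\alpha)(i-k+1)} .
\end{equation}
The right side is at most $32M^{-2\alpha}\cdot M^{-(1-\alpha)(i-k)}|t|$. So \eqref{eq:dv} implies the bound on $v_k(\tau)$ in (a), and
\[
|z_k(\tau)-z_k(0)|\le4|u|M^{-(1-\alpha)(i-k)} .
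\]
For $k\le i-l$ this is at most $4M^{-3\alpha(i-k)}$, so the next iterate is defined. Now \eqref{eq:dv} follows by induction on $k$, because variation of constants along the orbit of $z$ gives
\[
|v_k(\tau)-v_k(0)|\le\sum_{j<k}M^{k-j}|z_j(\tau)-z_j(0)|\,|v_j(\tau)|\le16|u||t|\sum_{j<k}M^{k-j-2(1-\alpha)(i-j)} .
\]
The shear has Jacobian one and does not change $y$. Hence the Jacobian of step $k$ varies by a factor $1+O(|z_k(\tau)-z_k(0)|)$, and $|dy(v_i)|\le C|v_{i-1}|$. Taking $l=1$ we obtain (a) and (b).

For (c), let $\xi_k$ be the pullback of $ds$ from time $i$ to time $k$ along the orbit of $z$. We regard it as a constant covector. It satisfies $|\xi_k|\le M^{i-k}$ and $\xi_k(v_k(0))=t$. Let $r_k(\tau)$ be the slope of $\xi_k\circ D\Phi_k(z+\tau\e)$. Then $r_0$ is constant and $r_i$ is the function in (c).

Take $k=i-l+1$. By \eqref{eq:dv}, both $\xi_k(v_k(\tau))$ and $\xi_{k-1}(v_{k-1}(\tau))$ equal $(1+o(1))t$ on $\mathbb D_l$. The covectors defining $r_k$ and $r_{k-1}$ are pullbacks by $D\Phi_{k-1}$ of covectors of norm at most $M^l$. So \eqref{eq:slope} gives
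\[
|r_k-r_{k-1}|\le C^lM^{2l}|J|/t^2\qquad\text{on }\mathbb D_l .
\]
By Cauchy's estimate, $r_k-r_{k-1}$ differs from its quadratic Taylor polynomial by at most $C^lM^{-(1-12\alpha)l}|u|^3|J|/t^2$ for $|u|\le M^{3/4}$. It remains to sum over $l$.
\end{proof}

\subsection{The matching equation}
Assume $\delta_0\le10^{-3}$ and let $z\in\mathcal C_n$. Write $P=D\Phi_n(z)$ and $\wt P=D\wt\Phi_n(z)$. Choose a unit covector $\eta_n$ with $|\eta_nP|=\|P\|$, and let $\eta_k$ be its pullback to time $k$. Define $\wt\eta_k$ in the same way. By \eqref{eq:add},
\begin{equation}\label{eq:angle}
\frac{|\eta_0\wedge\wt\eta_0|}{|\eta_0|\,|\wt\eta_0|}\le\frac{|\det\wt P|\,\|P\wt P^{-1}\|}{\|P\|\,\|\wt P\|}\le CM^{-2(-n|n)_0}\le M^{-n/50}.
\end{equation}
Choose $\e$ so that $|\eta_0(\e)|\ge|\eta_0|/\sqrt2$. Then $|\wt\eta_0(\e)|\ge|\wt\eta_0|/2$, and the two slopes differ by $O(M^{-n/50})$.

Call step $k$ of the future \emph{full} if $|\eta_k|\ge M^{1-\alpha}|\eta_{k+1}|$, and similarly for the past. The shear pulls a covector $(p,q)$ back to $(p,hp+q)$. Therefore, if $i\ge1$ and steps $i-1$ and $i$ are full, then
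\begin{equation}\label{eq:H}
\eta_i\parallel ds+H\,dy\ \text{ with }\ |H|\le CM^\alpha,\qquad\angle\big(\eta_i,dG(z_i)\big)=O(M^{-1+\alpha}).
\end{equation}
Here and below angles are taken between lines. In particular $H=F(z_i)+o(1)$ wherever $G_s(z_i)$ is bounded away from zero. The same holds for the past.

The \emph{pattern} of $z$ consists of $\e$ and the two sets of steps that are not full. Fix a pattern and a unit segment in the direction $\e$, parametrized by $\tau\in[0,1)$. Let $E$ be the set of parameters of the points of $\mathcal C_n$ with this pattern.

\begin{defi}
A pair of times $1\le i,k\le n/150-3$ is \emph{good} for $\tau_0\in E$ if, at the point $\tau_0$:
\begin{itemize}
\item \eqref{eq:hyp} holds for $\Phi$ at time $i$ and for $\wt\Phi$ at time $k$, with numbers $t$ and $\wt t$;
\item the ratio $\lambda=\wt t/t$ satisfies $\frac12M^{-1/2}\le|\lambda|\le2M^{1/2}$, and $y_i,\wt y_k\in I_0$;
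\item steps $i-1,\dots,i+2$ of the future and $k-1,\dots,k+2$ of the past are full.
\end{itemize}
\end{defi}

The last condition then holds at all points of $E$. Suppose that $|\lambda|$ is bounded below, and let $\tau\in E$ be such that $u=t(\tau-\tau_0)$ is bounded. Express the slopes of $\eta_0$ and $\wt\eta_0$ at $\tau$ by means of \eqref{eq:slope}, \eqref{eq:H} and Lemma \ref{lem:magnify}, applied at $\tau_0$. Multiply their difference by $t^2/\nu(y_0)$. In view of \eqref{eq:det} we obtain the \emph{matching equation}
\begin{equation}\label{eq:match}
(1+o(1))\frac{H(\tau)}{\nu(y_i)}+(1+o(1))\frac{\wt H(\tau)}{\lambda^2\nu(\wt y_k)}=\Pi(u)+o(1).
\end{equation}
Here $y_0,y_i,\wt y_k$ are taken at $\tau_0$, and $\Pi$ is a polynomial of degree at most two which does not depend on $\tau$. Indeed, the remainders from Lemma \ref{lem:magnify}(c) contribute $O(|\lambda|M^{-1+12\alpha})$, and \eqref{eq:angle} contributes $O(C^iM^{2i-n/50})$.

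\subsection{Rigidity of matching}
Let $q$ be the integer with $M^3\le2^q<2M^3$. Cut a dyadic interval $Q$ into $2^q$ equal \emph{cells}, and call a cell \emph{empty} if it misses $E$.

\begin{lemma}\label{lem:porous}
There is $\vartheta>0$, independent of $\delta_0$, such that the following holds for all large $h$. Let $(i,k)$ be good for $\tau_0\in E$, and let $Q\ni\tau_0$ be the dyadic interval with $1\le|Q|\min(|t|,|\wt t|)<2$. Then the proportion of empty cells in $Q$ is at least $\vartheta$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such configurations with $h\to\infty$ in which the proportion of empty cells tends to zero. We pass to subsequences freely.
\smallskip

\noindent\textbf{Step 1}: (the two scales are comparable). Suppose that $|\lambda|\to\infty$. The case $\lambda\to0$ is the same with past and future exchanged. In the coordinate $u$ the intervals $Q$ converge to an interval $U$ of positive length, and $z_i(\tau_0)\to(s,y)$. Take an interior point $u\in U$ with $G_s(s+u,y)\ne0$. We claim that there are points of $E$ which tend to $u$ and at which $\wt H/\lambda^2\to0$.

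If $|\lambda|\ge M^{1/4}$, any points of $E$ tending to $u$ will do, by \eqref{eq:H}. If $|\lambda|\le M^{1/4}$, Lemma \ref{lem:magnify}(b) shows that $\wt z_k(\tau)$ runs around a circle with speed $\lambda$ in the coordinate $u$, up to an error $o(1)$. So in any fixed subinterval of $U$, the quantity $|\wt G_s(\wt z_k)|$ exceeds a fixed positive constant on a fixed proportion of the cells. Some of these cells meet $E$, and there $\wt H$ is bounded. This proves the claim.

By \eqref{eq:match} at three values of $u$, the polynomials $\Pi$ are bounded. Passing to the limit, we find that $F(s+u,y)$ is a polynomial on $U$. This is impossible, since it is meromorphic near $\R$ and has poles. Hence $\lambda$ tends to a finite nonzero limit.
\smallskip

\noindent\textbf{Step 2}: (limits at three scales). Let $p\in\{0,1,2\}$. Consider a sequence of dyadic intervals $Q'\subset Q$ in which the proportion of empty cells of $Q$ tends to zero, together with points $\tau'\in E\cap Q'$. Suppose that \eqref{eq:hyp} holds at $\tau'$ for the times $i+p$ and $k+p$, with numbers $t'$ and $\wt t'$, and that
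\[
|Q'|\asymp1/|t'|\asymp1/|\wt t'|\asymp M^{-p}|Q| .
\]
A limit $(s,y,\wt s,\wt y,\lambda)\in X\times X\times\R$ of $(z_{i+p}(\tau'),\wt z_{k+p}(\tau'),\wt t'/t')$ will be called a \emph{matching of depth $p$}. Step 1 provides a matching of depth $0$.

For any matching, the set $E$ becomes dense in the limit $U$ of the intervals $t'(Q'-\tau')$. Equation \eqref{eq:match} applies at $\tau'$, at the times $i+p$ and $k+p$. In the limit it shows that
\begin{equation}\label{eq:F}
\frac{F(s+u,y)}{\nu(y)}+\frac{\wt F(\wt s+\lambda u,\wt y)}{\lambda^2\nu(\wt y)}
\end{equation}
is a polynomial on $U$, and hence on $\R$. So the two terms have the same real poles. These form a nonempty discrete set with periods $2\pi$ and $2\pi/\lambda$. Thus \emph{$\lambda$ is rational}. Then \eqref{eq:F} is periodic, so \emph{it is constant}.

Now let $p\le1$, and let $u$ be an interior point of $U$ at which $G_s(s+u,y)$ and $\wt G_s(\wt s+\lambda u,\wt y)$ are nonzero. Cut $Q'$ into about $M$ equal dyadic intervals. Among them we can choose intervals $Q''$ which tend to $u$ and in which the proportion of empty cells tends to zero. Pick $\tau''\in E\cap Q''$. By Lemma \ref{lem:magnify}(a),(b), condition \eqref{eq:hyp} holds at $\tau''$ one step later, with
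\[
t''=(1+o(1))\,h\,G_s(s+u,y)\,t',\qquad\wt t''=(1+o(1))\,h\,\wt G_s(\wt s+\lambda u,\wt y)\,\wt t' .
\]
We obtain a matching of depth $p+1$ with
\[
y^+=G(s+u,y),\qquad\wt y^+=\wt G(\wt s+\lambda u,\wt y),\qquad\lambda^+=\frac{d\wt y^+/du}{dy^+/du}.
\]
The function $\lambda^+(u)$ is meromorphic and takes only rational values on an interval, so it is constant. Thus every matching of depth at most one satisfies
\begin{equation}\label{eq:G}
\wt G(\wt s+\lambda u,\wt y)=\lambda^+G(s+u,y)+\mathrm{const}\quad\text{for all }u\in\R,\qquad\lambda^+\in\mathbb Q\setminus\{0\}.
\end{equation}

\noindent\textbf{Step 3}: (contradiction). Apply this construction to the matching of depth $0$ and let $u$ vary. By \eqref{eq:G} we get matchings of depth $1$ for uncountably many $y$. They all have the same ratio $\lambda$, and they satisfy $\wt y=\lambda y+y_*$ with the same $y_*$. For each such $y$, by \eqref{eq:G} and the constancy of \eqref{eq:F}, there are a phase $\phi\in[0,2\pi]$, a rational $\lambda^+\neq0$ and a number $\omega>0$ such that, as functions of $\sigma\in\R$,
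\begin{align}
\wt G(\lambda\sigma+\phi,\lambda y+y_*)&=\lambda^+G(\sigma,y)+\mathrm{const},\label{eq:one}\\
\wt F(\lambda\sigma+\phi,\lambda y+y_*)&=-\omega F(\sigma,y)+\mathrm{const}.\label{eq:two}
\end{align}
Keep uncountably many pairs $(\phi,y)$, with distinct $y$, that share the same $\lambda^+$. All but countably many of them are limits of others. Fix such a pair. Taking difference quotients of \eqref{eq:one} along a sequence of pairs converging to it, we get
\[
\beta_1\wt G_s+\beta_2\lambda\wt G_y=\beta_2\lambda^+G_y+\mathrm{const}
\]
for some unit vector $(\beta_1,\beta_2)$. Differentiating \eqref{eq:one} in $\sigma$ gives $\lambda\wt G_s=\lambda^+G_s$. Since $G_s$ is not constant, $\beta_2\neq0$. Therefore, modulo the span of $1$ and $G_s$,
\[
\lambda\wt G_y\equiv\lambda^+G_y .
\]
On the other hand, multiplying \eqref{eq:two} by $\lambda\wt G_s=\lambda^+G_s$ gives
\[
\lambda\wt G_y\equiv-\omega\lambda^+G_y .
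\]
As $1+\omega\ne0$, the function $G_y(\cdot,y)$ lies in the span of $1$ and $G_s(\cdot,y)$. So the Gram determinant of these three functions vanishes for uncountably many $y$. It is analytic on $I$, so it vanishes identically, contrary to (H3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cancel}]
Let $\tau_0\in E$. For large $h$ the norms of $\eta_0,\wt\eta_0,v_n,\wt v_n$ are at least $M^{(1-2\delta_0)n}$. Hence at most $2\delta_0n/\alpha$ steps on each side are not full. By Pliss' lemma, all but $2\delta_0n/\alpha$ times $i\in[1,n]$ are \emph{hyperbolic}, in the sense that $|v_j|\le M^{-(1-\alpha)(i-j)}|v_i|$ for all $j<i$. At such a time $|dy(v_i)|=o(|v_i|)$, so \eqref{eq:hyp} holds. The same is true for the past.

To a hyperbolic time $i\le n/200$ assign the first $k=k(i)$ with $|\wt v_k|\ge M^{-1/2}|v_i|$. Then $|\wt v_k|\le M^{1/2}|v_i|$ and $1\le k\le i+2\delta_0n+1$. Each $k$ is assigned at most twice, because $|v_i|$ grows by a factor at least $M^{1-\alpha}$ from one hyperbolic time to the next. If $z_i\in K$ and $z_{-k}\in K$, then $y_i,\wt y_k\in I_0$. So by \eqref{eq:freq} the pair $(i,k(i))$ is good for at least
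\[
(1-0.1-0.2)\,n/200-C\delta_0n-Cn_0\ \ge\ n/400
\]
values of $i$, provided that $\delta_0$ is small and $n/n_0$ is large.

Call a dyadic interval \emph{porous} if its proportion of empty cells is at least $\vartheta$. Keeping every fifth good pair, we see from Lemma \ref{lem:porous} that each point of $E$ lies in at least $n/2000$ porous intervals whose generations differ by at least $q$. Cover $E$ by the maximal porous intervals and delete their empty cells. Inside each remaining cell take the maximal porous intervals, and repeat. Each round multiplies the total length by at most $1-\vartheta$. Thus $|E|\le(1-\vartheta)^{n/2000}$.

The number of patterns is at most $2\exp(\ve n)$, where $\ve\to0$ as $\delta_0\to0$. Choose $\delta_0$ so that $\ve<\vartheta/4000$. By Fubini's theorem, $\mathcal C_n$ has area at most $C\exp(-c_0n)$ in each unit square. The bound $\nu\le C/(1+y^2)$ finishes the proof.
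\end{proof}

\section{Bridges}\label{sect:bridge}

\subsection{Long contracted curves}
Here it is convenient to use the maps $g=B\circ\Sh=BfB^{-1}$ and $\wt g=\wt B\circ\Sh=Rf^{-1}R$. Given $n\ge1$ and a constant unit covector $\eta$, write $w_k=g^kw$ and $\eta_k(w)=\eta\circ Dg^{n-k}(w_k)$, and set
\[
\Lambda_\alpha(n,\eta)=\big\{w\in X:\ |\eta_k(w)|\le M^{-(1-\alpha)k}|\eta_0(w)|\ \text{ for }1\le k\le n\big\}.
\]

\begin{lemma}\label{lem:leaves}
There is a function $\zeta$ on $\T\times\R$, with supremum norm and Lipschitz constant at most $M^{-1/2}$, that has the following property. Suppose that $w\in\Lambda_\alpha(n,\eta)$ is joined to $w'$ inside $X$ by a solution of $dy/ds=\zeta$, over an $s$-interval of length at most $4\pi$. Then $\dist(g^nw,g^nw')\le M^{-0.9n}$. The same holds for $\wt g$.
\end{lemma}

\begin{proof}
We have $\eta_k=\eta_{k+1}\,DB(B^{-1}w_{k+1})\,D\Sh$ and $\det D\Sh=1$. Hence, for any two points $w,w'$, descending induction gives
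\begin{equation}\label{eq:wedge}
|\eta_k\wedge\eta_k'|\le\sum_{j=k+1}^nC^{j-k}\dist(w_j,w_j')\,|\eta_j|\,|\eta_j'| .
\end{equation}
Let $w,w'\in\Lambda_{2\alpha}$. Since $\dist(w_j,w'_j)\le M^j\dist(w,w')$, we get $\angle(\eta_0,\eta_0')\le CM^{-1+4\alpha}\dist(w,w')$. Also $|\eta_0(\partial_s)|\le C|\eta_1|\le CM^{-1+2\alpha}|\eta_0|$. So the function $\zeta=-\eta_0(\partial_s)/\eta_0(\partial_y)$ obeys the required bounds on $\Lambda_{2\alpha}$. Extend it to $\T\times\R$ with the same bounds.

Follow a solution from $w\in\Lambda_\alpha$, and suppose that it stays in $\Lambda_{2\alpha}$ up to a point $w'$. Its tangent vector $v$ lies in $\ker\eta_0$, so $|Dg^kv|=|\det Dg^k|\,|v|\,|\eta_k|/|\eta_0|$. Therefore
\[
\dist(w_k,w_k')\le M^{-(1-3\alpha)k},\qquad1\le k\le n .
\]
At both points $M^{-k}\le|\eta_k|/|\eta_0|\le M^{-(1-2\alpha)k}$. Thus \eqref{eq:wedge} gives $\angle(\eta_k,\eta_k')\le M^{-(1-7\alpha)k}$. The ratios $|\eta_{k-1}|/|\eta_k|$ at $w$ and at $w'$ are at least $M^{1-2\alpha k}$, and they differ by at most $CM^{1-(1-7\alpha)k}$. Their quotient is $1+O(M^{-(1-9\alpha)k})$. Multiplying, we find
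\[
|\eta_k'|/|\eta_0'|\le2M^{-(1-\alpha)k}<M^{-(1-2\alpha)k}.
\]
So $w'$ is an interior point of $\Lambda_{2\alpha}$. By continuity the solution never leaves this set, and the lemma follows.
\end{proof}

Fix $\sigma\in\T$. For $w$ in a small disk, follow the solution through $w$ to the segment $\{s=\sigma\}$, and let $Y(w)$ be the height at which it arrives. By Gronwall's inequality, $Y-y$ has supremum norm and Lipschitz constant $O(M^{-1/2})$. Define $\wt Y$ from $\wt g$ and a segment $\{s=\wt\sigma\}$ in the same way. If $G_s(z_*)\ne0$, then $(y,G)$ are coordinates on a small disk around $z_*$. On this disk, for large $h$, the map
\begin{equation}\label{eq:chart}
\Psi(z)=\big(\wt Y(Rz),\,Y(Bz)\big)
\end{equation}
is therefore uniformly bi-Lipschitz, and its image contains a fixed rectangle around $(y_*,G(z_*))$.

\subsection{The bridge inequality}
The next statement is the analog for our maps of the bridge estimate of \cite{OAI}.

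\begin{prop}\label{prop:bridge}
Let $p\ge100n_0$, and let $\varphi_-,\varphi_+\geq0$ be bounded $A$-Lipschitz functions on $X$. Then
\[
\E\big[\varphi_-(z_0)\,\varphi_+(z_p)\,\mathbf 1_{\{x[0,p]\le10^{-4}\}}\big]\le C\big(\E\varphi_-+AM^{-p/4}\big)\big(\E\varphi_++AM^{-p/4}\big).
\]
\end{prop}

\begin{proof}
Let $x[0,p]\le10^{-4}$. For suitable $\eta,\wt\eta\in\{ds,dy\}$, the covectors $\eta\circ Dg^p(Bz_0)$ and $\wt\eta\circ D\wt g^{\,p}(Rz_p)$ have norms at least $M^{(1-2\cdot10^{-4})p}$. By \eqref{eq:freq} and Pliss' lemma, at least $p/5$ times $j\in[p/3,2p/3]$ satisfy
\begin{equation}\label{eq:middle}
z_j\in K,\qquad Bz_j\in\Lambda_\alpha(p-j,\eta),\qquad Rz_j\in\wt\Lambda_\alpha(j,\wt\eta).
\end{equation}
Average over $j$ and sum over $\eta,\wt\eta$. It then suffices to bound the integral over the event \eqref{eq:middle} for one choice of $j,\eta,\wt\eta$. We take $z_j$ as the variable of integration, and cover $K$ by finitely many disks on which \eqref{eq:chart} is defined.

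We have $z_p=B^{-1}g^{p-j}Bz_j$ and $z_0=R\,\wt g^{\,j}Rz_j$. On the event \eqref{eq:middle}, Lemma \ref{lem:leaves} gives
\[
\varphi_+(z_p)\le\varphi_+\big(B^{-1}g^{p-j}(\sigma,Y)\big)+AM^{-p/4},\qquad
\varphi_-(z_0)\le\varphi_-\big(R\,\wt g^{\,j}(\wt\sigma,\wt Y)\big)+AM^{-p/4},
\]
where $(\wt Y,Y)=\Psi(z_j)\in I_0\times I_0$. Change variables by $\Psi$. The integral is then at most a constant times the product of the integrals of the two right-hand sides over $I_0$. Finally, average over $\sigma$ and $\wt\sigma$. Since $\nu$ is bounded below on $I_0$ and all the maps preserve $\mu$, this gives the claim.
\end{proof}

\section{Entropy and the large ergodic component}\label{sect:proof}

In this section the lengths $m,n,N,n_1$ are powers of two, unless stated otherwise. Fix
\[
a_1=10^{-5},\qquad\delta=\min(\delta_0/2,\ a_1/32),\qquad a=\delta/10,
\]
and a power of two $L\ge8/\delta$.

\subsection{Transitions between slow and fast growth}
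Elliptic islands, if there are any, are expensive at all scales. So the probabilities that an interval is expensive need not be summable over the scales. We show that the probabilities that an expensive interval adjoins a cheap one are summable.

Let $\psi:\R\to[0,1]$ be a Lipschitz function, equal to $1$ on $[a,2a_1]$ and to $0$ outside $[a/2,3a_1]$. Put
\[
T_m=\psi\big(x[-2m,0]\big)^2+a_1^{-2}\big(x[-2m,0]-x[0,2m]\big)^2 .
\]
Then $T_m\ge1$ whenever $x[-2m,0]>a$ and $x[0,2m]\le a_1$.

\begin{lemma}\label{lem:trans}
There is a constant $x_*>0$ such that $\bar x_N\le x_*$ implies
\[
\sum_{4n_0\le m\le N/32}\E T_m\le C(\bar x_N+M^{-1}).
\]
\end{lemma}

\begin{proof}
Let $V_m=\E(x[0,m]-x[m,2m])^2$. The variable $x[0,2m]\in[0,2]$ is at least the average of $x[0,m]$ and $x[m,2m]$, and the mean excess is $\bar x_{2m}-\bar x_m$. Hence
\[
\E\,x[0,2m]^2\le\E\,x[0,m]^2-V_m/4+4(\bar x_{2m}-\bar x_m).
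\]
Summation gives $\sum_{m\le N/2}V_m\le24\,\bar x_N$. This takes care of the second term in $T_m$.

For the first term, let $u_r=x[2rm,2(r+1)m]$ for $0\le r\le15$. Let $\Omega$ be the event on which
\[
\sum_{r<15}|u_{r+1}-u_r|\le a_1\qquad\text{and}\qquad c[0,32m]-2m\sum_ru_r\le a_1m .
\]
Put $W_m=V_{2m}+\bar x_{32m}-\bar x_{2m}$. By Chebyshev's and Markov's inequalities, $\PP(\Omega^c)\le CW_m$. If $\Omega$ holds and $\psi(u_0)>0$, then all $u_r\le4a_1$, and so $x[2m,30m]\le5a_1$. Use the inequality
\[
\psi(u_0)^2\le2\psi(u_0)\psi(u_{15})+\big(\psi(u_0)-\psi(u_{15})\big)^2,
\]
and apply Proposition \ref{prop:bridge} to the interval $[2m,30m]$, with the Lipschitz bound \eqref{eq:lip}. We get
\[
\E\psi(u_0)^2\le CW_m+C\big(\E\psi(u_0)\big)^2+CM^{-m}.
\]
By the Cauchy--Schwarz inequality,
\[
(\E\psi(u_0))^2\le\PP(u_0\ge a/2)\,\E\psi(u_0)^2\le(2x_*/a)\,\E\psi(u_0)^2 .
\]
For small $x_*$ this term is absorbed into the left side. It remains to note that $\sum_{m\le N/32}W_m\le C\bar x_N$.
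\end{proof}

\subsection{Induction over scales}

\begin{defi}
A time $j$ is \emph{blocked at scale $n$} if $x[j-n,j]>\delta$ and $x[j,j+n]>\delta$.
\end{defi}

A time that becomes blocked has met obstacles on both sides of a bridge. This makes the probability of such an event quadratically small.

\begin{lemma}\label{lem:block}
Let $n=32Lm$ with $m\ge4n_0$. The probability that $0$ is blocked at scale $n$, but not at scale $n/L$, is at most $C(\E T_m+M^{-m})(\bar x_{2m}+M^{-m})$.
\end{lemma}

\begin{proof}
Call the intervals $[rm,(r+2)m]$, $r\in\mathbb Z$, \emph{links}. On the event in question, one of the intervals $[-32m,0]$ and $[0,32m]$ has cost at most $32\delta m\le a_1m$. Denote it by $[j_-,j_+]$. All links inside it have mean cost at most $a_1$.

Some link inside $[j_+-m,n]$ has mean cost greater than $a$. Otherwise Lemma \ref{lem:local} would give $c[0,n]\le5a(n+m)+96m<\delta n$. Let $[p_+,p_++2m]$ be the first such link. In the same way, let $[p_--2m,p_-]$ be the last link inside $[-n,j_-+m]$ with mean cost greater than $a$.

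The interval $[p_-,p_+]$ has length at least $30m$, and all links inside it have mean cost at most $a_1$. Hence $x[p_-,p_+]\le5a_1$ by Lemma \ref{lem:local}. Moreover $T_m(z_{p_-})\ge1$ and $x[p_+,p_++2m]/a\ge1$. There are at most $CL^2$ possible pairs $(p_-,p_+)$. For each of them apply Proposition \ref{prop:bridge} with $\varphi_-=T_m$ and $\varphi_+=x[0,2m]/a$, using \eqref{eq:lip}.
\end{proof}

Let $n_1\ge Cn_0$, with $C$ large. Let $Z_N\subset\mathbb Z$ be the random set of times $j$ such that, for some scale $n\in[n_1,4N]$, either $j$ is blocked at scale $n$ or $z_j\in\mathcal C_n$.

\begin{lemma}\label{lem:sparse}
Let $k$ be any integer with $n_1\le k\le N$. If $Z_N$ has at most $\delta k/10$ points in $[-2k,k]$, then $c[-k,0]\le k/10$.
\end{lemma}

\begin{proof}
Take the scale $n\in[2k,4k)$. Every time $j\in[-2k,k]\setminus Z_N$ is cheap on the left ($c[j-n,j]\le\delta n$) or cheap on the right ($c[j,j+n]\le\delta n$). The first of these times lies in $[-2k,-k]$, and the last lies in $[0,k]$. If the first is cheap on the right, or the last is cheap on the left, then $c[-k,0]\le\delta n\le k/10$.

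Otherwise there are two consecutive such times $j<j'$, with $j$ cheap on the left and $j'$ cheap on the right. Since $j'-j\le\delta k/10+1$, we have $c[j,j+n]\le\delta n+3(j'-j)\le\delta_0n$. As $z_j\notin\mathcal C_n$, it follows that
\[
c[-k,0]\le c[j-n,j+n]\le n/40\le k/10 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:uniform}
As $h\to\infty$, one has $\sup_N\E\Delta[0,N]/N\to0$.
\end{prop}

\begin{proof}
We first keep $n_0,n_1$ fixed. The terms $o(1)$ below may depend on them, but not on $N$. In Lemma \ref{lem:shadow}, the lengths $k<n_1$ contribute $o(1)$ by Lemma \ref{lem:short}. For the remaining lengths use Lemma \ref{lem:sparse} and the maximal ergodic inequality. This gives
\[
\bar x_N\le\E b+C\,\PP(0\in Z_N)+o(1).
\]
Assume that $\bar x_{N/2}\le x_*$. There are three contributions to $\PP(0\in Z_N)$.
\begin{itemize}
\item The events $\mathcal C_n$ contribute at most $C\exp(-c_0n_1)$, by Proposition \ref{prop:cancel}.
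\item Blocking at one of the $\log_2L$ scales $n_1\le n<Ln_1$ has probability at most $C\,\E b+o(1)$, by Markov's inequality and Lemma \ref{lem:short}.
\item If the first scale $n\ge n_1$ at which $0$ is blocked lies in $[Ln_1,4N]$, then Lemma \ref{lem:block} applies with $32m\le N/2$. By Lemma \ref{lem:trans}, the sum over these scales is at most $C(\bar x_{N/2}+M^{-1})^2$.
\end{itemize}
Hence, with a constant $C_1$ independent of $n_0,n_1,N$ and $h$,
\[
\bar x_N\le C_1\big(\E b+\exp(-c_0n_1)\big)+o(1)+C_1\bar x_{N/2}^{\,2}.
\]
Let $0<\ve\le\min(x_*,1/(2C_1))$. Choose $n_0$, then $n_1$, and then $h$ so large that $\bar x_1\le\ve$ and the terms not involving $\bar x_{N/2}$ add up to at most $\ve/2$. By induction, $\bar x_N\le\ve$ for all $N$.
\end{proof}

Since $\|Df^N\|\ge C^{-N}M^{N-\Delta[0,N]}$ and $\lambda_+\le\log M$, Proposition \ref{prop:uniform} and the subadditive ergodic theorem give $\int\lambda_+d\mu=(1+o(1))\log h$. This is the first part of Theorem \ref{thm:shear}.

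\subsection{One component fills almost everything}
The last step is a version of Hopf's argument. It uses the fact that the curves of Lemma \ref{lem:leaves} go all the way around the annulus.

\begin{prop}\label{prop:hopf}
Let $h\to\infty$, and let $A=A_h$ be measurable sets, each invariant under some positive power of $f$. Then $\mu(A)(1-\mu(A))\to0$.
\end{prop}

\begin{proof}
For any invertible matrix $P$, the average of $\log(\|P\|/|\eta P|)$ over unit covectors $\eta$ is at most $\log2$. So for each $N$ there is $\eta$ with $\E\log(\|Dg^N\|/|\eta Dg^N|)\le\log2$. By Proposition \ref{prop:uniform} and Pliss' lemma, the mean proportion of times $j<N$ with $g^jw\notin\Lambda_\alpha(N-j,\eta)$ is $o(1)$, uniformly in $N$. Choosing a suitable $j\le N/2$, we see that for each $h$ there are arbitrarily large integers $n$, and covectors $\eta$, with $\mu(\Lambda_\alpha(n,\eta))\geq1-o(1)$.

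For fixed $h$ there are only finitely many sets $g^n(BA)$. Approximate their indicators within $1/h$ in $L^1$ by Lipschitz functions with values in $[0,1]$. Take $n$ as above, so large that $M^{-0.9n}$ times each Lipschitz constant is less than $1/h$. Let $\varphi$ be the approximation for $g^n(BA)$, and put $u(Y)=\varphi(g^n(0,Y))$. Define $Y(w)$ by following solutions leftwards to $\{s=0\}$. Lemma \ref{lem:leaves}, and the same construction for $\wt g$, give
\[
\mathbf 1_A(z)-u(Y(Bz))\to0,\qquad\mathbf 1_A(z)-\wt u(\wt Y(Rz))\to0
\]
in measure on compact subsets of $X$.

Every circle $\{y=y_*\}$ contains a point $z_*$ with $G_s(z_*)\ne0$ such that neither $z_*$ nor $Bz_*$ lies on $\{s=0\}$. By \eqref{eq:chart}, $\wt u(\wt Y)-u(Y)\to0$ in measure on a fixed rectangle around $(y_*,G(z_*))$. By Fubini's theorem, on a neighborhood of $y_*$ the function $\wt u$ differs from a constant (depending on $h$) by a function that tends to zero in measure. Since $I$ is connected, the same constant serves on every compact subinterval. Hence $\mathbf 1_A$ is asymptotically constant in measure, as claimed.
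\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:shear}]
Let $0<\ve<1/3$. For large $h$, Proposition \ref{prop:hopf} shows that every set invariant under a power of $f$ has measure less than $\ve$ or greater than $1-\ve$. For each $q\ge1$, the $f^q$-invariant sets of the second kind are closed under countable intersections. So there is a smallest one, $A_q$, up to null sets. By minimality, $f^q$ is ergodic on $A_q$ and $f(A_q)=A_q$. Thus $A_q=A_1$ for all $q$, and $A_1$ is the required set.
\end{proof}

\medskip

We end with some questions that these arguments leave open.
\begin{itemize}
\item Is there an analytic table and a finite height for which the puck is exactly ergodic?
\item Is the entropy equal to $\log h+\int\log|G_s|\,d\mu+o(1)$? Our use of compactness gives neither a rate nor a value of $h_0$.
\item Does the vortex billiard of \cite{DGK} have positive metric entropy in every noncircular analytic table? Its delay contains no large parameter, so Theorem \ref{thm:main} does not apply.
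\end{itemize}

\end{document}
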